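\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\s}{\mathbf{s}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hb}{\overline{\mathfrak{h}}}
\newcommand{\tb}{\overline{\mathfrak{t}}}
\newcommand{\hp}{\mathfrak{h}'}

\title{On blowing up extremal K\"ahler manifolds along semistable centres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The blowup of an extremal K\"ahler manifold along a relatively balanced
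submanifold is shown to carry extremal metrics in classes with small
exceptional divisors, with no restriction on the codimension. For a
semistable centre whose balanced limit is smooth, existence is equivalent
to relative K-polystability, and is decided by the degenerations of the
centre. For blowups of points with equal weights on a K\"ahler-Einstein
manifold or a cscK surface, we find a necessary and sufficient condition
for a cscK metric with no assumption on the limit. The proofs are
variational.
\end{abstract}
\maketitle

\section{Introduction}
Let $\omega$ be an extremal K\"ahler metric on a compact manifold $M$ of
dimension $m\geqslant2$, so that its scalar curvature $\s(\omega)$ generates
a Killing field $J\nabla\s(\omega)$. Let $Z$ be a disjoint union of
connected complex submanifolds $Z_1,\ldots,Z_n$ of codimensions
$k_i\geqslant2$, and let $\pi:X\to M$ be the blowup along $Z$, with
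exceptional divisors $E_i$. We ask when the class
\[ \alpha_\epsilon=\pi^*[\omega]-2\pi\sum_i\epsilon_i[E_i] \]
contains an extremal metric. The size of $E_i$ is best measured by
\[ \delta_i=\frac{(2\pi)^{k_i}\epsilon_i^{k_i-1}}{(k_i-2)!},
\qquad \delta=\sum_i\delta_i. \]
Fix weights $w_i>0$ with sum $1$. We call $\epsilon$ \emph{small} if
$\delta+\sum_i|\delta_i/\delta-w_i|$ is less than a positive constant
depending only on $M,\omega,Z$ and $w$.

Let $G$ be the connected group of Hamiltonian isometries of $\omega$, and let
$\mu$ be the moment map of mean zero. Using the $L^2$ product of
Hamiltonians we regard $\mu$ as taking values in the Lie algebra
$\mathfrak g$. With the notation $\omega^{[j]}=\omega^j/j!$, set
\[ \mu_w(Z)=\sum_iw_i\int_{Z_i}\mu\,\omega^{[m-k_i]}\in\mathfrak g. \]

\begin{thm}\label{thm:main}
If the vector fields $J\nabla\s(\omega)$ and $\mu_w(Z)$ are tangent to $Z$,
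then $\alpha_\epsilon$ contains an extremal metric for all small $\epsilon$.
\end{thm}

For points, with fixed ratios of the $\epsilon_i$, this is the main theorem
of Sz\'ekelyhidi~\cite{Sz12}, which extends work of
Arezzo-Pacard~\cite{AP06,AP09} and Arezzo-Pacard-Singer~\cite{APS}.
Seyyedali-Sz\'ekelyhidi~\cite{SS} proved it for a submanifold of codimension
greater than two, and left codimension two open.
Boucksom-Jonsson-Trusiani~\cite{BJT} allow any codimension, but they need $Z$
to be invariant under a maximal torus of $G$. The hypothesis of
Theorem~\ref{thm:main} then holds automatically. The twisted cubic in
$\mathbf P^3$ is a simple example that neither result covers. It is preserved
by an irreducible action of $SU(2)$, so $\mu_w(Z)=0$.

The condition in Theorem~\ref{thm:main} is a form of relative Chow
polystability. In the projective case Stoppa~\cite{Sto} and
Della Vedova~\cite{DV} showed that an unstable centre obstructs existence, so
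the remaining question concerns strictly semistable centres. For a single
point this was settled by Sz\'ekelyhidi~\cite{Sz15} (for constant scalar
curvature, or cscK, metrics with $m>2$) and by Dervan-Sektnan~\cite{DS}.
Our second result allows several components of any dimension.

Assume that $J\nabla\s(\omega)$ is tangent to $Z$. After moving $Z$ by the
complexified group $G^c$, there is a torus $T\subset G$ which is a maximal
compact torus in the stabilizer of $Z$ in $G^c$, and whose Lie algebra
$\mathfrak t$ contains $J\nabla\s(\omega)$. Let $H\subset G$ be the
centralizer of $T$. Let $\cS$ be the space of $n$-tuples of disjoint,
connected, $T$-invariant submanifolds of codimensions $k_i$, with the
topology of smooth convergence.

\begin{thm}\label{thm:iff}
Suppose that the closure of $H^c\cdot Z$ in $\cS$ contains an element $Z_0$
with $\mu_w(Z_0)\in\mathfrak t$. For all small $\epsilon$ the following are
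equivalent.
\begin{enumerate}
\item[(i)] The class $\alpha_\epsilon$ contains an extremal metric.
\item[(ii)] $(X,\alpha_\epsilon)$ is K-polystable relative to $T$, for smooth
$T$-equivariant test-configurations with reduced central fibre.
\item[(iii)] Let $Z'\in H^c\cdot Z$, and let $\lambda:\mathbf C^*\to H^c$
complexify a circle in $H$ not contained in $T$. If
$Z_\lambda=\lim_{t\to0}\lambda(t)Z'$ exists in $\cS$ and $\alpha_\epsilon$ is
K\"ahler on $Bl_{Z_\lambda}M$, then the relative Futaki invariant of
$\lambda$ on $(Bl_{Z_\lambda}M,\alpha_\epsilon)$ is positive.
\end{enumerate}
\end{thm}

The invariants in (iii) are given explicitly by \eqref{eq:mu} below. Since
the ratios $\delta_i/\delta$ may vary in a full neighbourhood of $w$, the
theorem also describes what happens as the weights cross a wall. For
wall-crossing near a fixed cscK manifold see Sektnan-Tipler~\cite{ST}.

One would like to drop the assumption that $Z_0$ is smooth. In that form the
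statement is false: at the end of Section~\ref{sec:stab} we give six points
in $\mathbf P^2$ for which (iii) holds and (i) fails. The reason is that
points may collide in the limit. In two basic cases we can account for
collisions completely.

\begin{thm}\label{thm:points}
Let $p=(p_1,\ldots,p_n)$ be distinct points of $M$, and let all the
$\epsilon_i$ equal a sufficiently small number $\epsilon$.
\begin{enumerate}
\item[(1)] If $\omega$ is K\"ahler-Einstein, then $\alpha_\epsilon$ contains
a cscK metric if and only if $p$ is polystable, that is,
$\sum_i\mu(q_i)=0$ for some $q\in G^c\cdot p$.
\item[(2)] If $m=2$ and $\omega$ is cscK, then $\alpha_\epsilon$ contains a
cscK metric if and only if both of the following hold:
\begin{enumerate}
\item[(a)] $\sum_i\mu(q_i)=0$ for some $q\in\overline{G^c\cdot p}\subset M^n$
whose entries are distinct;
\item[(b)] $\sum_i(\mu+\kappa_\epsilon\Delta\mu)(q_i)=0$ for some
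$q\in G^c\cdot p$.
\end{enumerate}
Here $\kappa_\epsilon=-\hat s\epsilon^2/(6-3\hat s\epsilon)$, and $\hat s$ is
the average scalar curvature of $\alpha_\epsilon$.
\end{enumerate}
\end{thm}

Part (1) extends the criterion of \cite[Corollary 7]{Sz12} from one point to
any number of points. Its new content is that strictly semistable
configurations never give cscK metrics. Part (2) is the version for several
points of the criterion in \cite[Conjecture 6]{Sz12}. For other semistable
centres with a singular limit we do not obtain a criterion, and the
equivalence of existence with K-polystability remains open for them.

As in \cite{Sz12}, we let the centre move in its orbit and reduce to a finite
dimensional problem. However we do not solve a gluing equation. For each
position of the centre we write down a metric whose scalar curvature is
correct up to an error bounded \emph{from below} by $-C\delta$. By convexity,
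this one-sided bound controls the Mabuchi energy near that metric up to a
small multiple of $\delta$. A compactness argument modelled on \cite{BJT}
shows that every metric of low energy is near one of these metrics, and the
theorem of Chen-Cheng~\cite{CC} and He~\cite{He} then applies. Lower bounds
on scalar curvature have been studied variationally by Sha~\cite{Sha}.
Metrics on blowups whose scalar curvature converges uniformly were
constructed by Miao-Yang~\cite{MY} and Sha-Wang~\cite{SW}. Here we need only
a one-sided bound, but with the precise rate $\delta$.

Section~\ref{sec:git} contains the finite dimensional arguments, and
Section~\ref{sec:back} lists the results on the Mabuchi energy that we use.
In Section~\ref{sec:main} we prove Theorem~\ref{thm:main} assuming two
propositions, which are established in Section~\ref{sec:est}.
Theorems~\ref{thm:iff} and~\ref{thm:points} are proved in
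Section~\ref{sec:stab}.

\section{Semistable centres in GIT}\label{sec:git}
Our conventions are $dd^c=i\partial\overline\partial$,
$\Delta=\mathrm{tr}_\omega dd^c$ and $\s(\omega)=\mathrm{tr}_\omega\Ric$.
Let $\tb\subset\hb$ be the spaces of Hamiltonians for $T$ and $H$, including
the constants, and let $\hp$ be the $L^2$-orthogonal complement of $\tb$ in
$\hb$. For $h\in\hb$ let $v_h$ be the gradient field, scaled so that
$\mathcal L_{v_h}\omega=dd^ch$, and write $e^{th}\in H^c$ for its flow. For
$g\in H^c$ choose $f_g$ with $g^*\omega=\omega+dd^cf_g$.

We give $\cS$ its structure as a reduced, locally closed subspace of a
product of Douady spaces. Let $\|h\|_{Z_i}$ be the $L^2$ norm of the
component of $\nabla^{1,0}h$ normal to $Z_i$, and put
$\|h\|_Z^2=\sum w_i\|h\|_{Z_i}^2$. This normal component is a holomorphic
section, so $\|h\|_{Z_i}$ controls its $C^1$ norm, uniformly on compact
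subsets of $\cS$. Let $\mu'(Z)$ be the projection of $\mu_w(Z)$ to $\hp$.
Integration by parts on the $Z_i$ gives
\begin{equation}\label{eq:hess}
\frac d{dt}\langle\mu'(e^{th}Z),h\rangle=\|h\|^2_{e^{th}Z},\qquad h\in\hp.
\end{equation}

The quotient $Y=H\backslash H^c/T^c$ is a Hadamard manifold, whose geodesics
are the curves $[e^{th}g]$ with $h\in\hp$. The relative Kempf-Ness functional
$\cK:Y\to\mathbf R$ has gradient $\mu'(gZ)$ at $[g]$. By \eqref{eq:hess} it
is convex, with bounded Hessian. As for any convex function, its downward
gradient flow does not increase distances, and along a flow line $|\nabla\cK|$
is nonincreasing and $\cK\to\inf\cK$.

We will use two \L ojasiewicz inequalities. Consider either $F=|\mu'|^2$ and
$\xi=\mu'(Z')$, or $F=\langle\mu',h\rangle$ and $\xi=h$ for a fixed
$h\in\hp$. Given a compact subset of $\cS$ and $c\in\mathbf R$, there are
$C$ and $\vartheta\in[\frac12,1)$ such that on this subset
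\begin{equation}\label{eq:loj}
|F(Z')-c|^\vartheta\leqslant C\|\xi\|_{Z'}\quad
\text{whenever $|F(Z')-c|$ is small.}
\end{equation}
Indeed, extremal metrics are real analytic, so $F$ pulls back to a real
analytic function on a resolution of $\cS$. The derivative of
$\int_{Z'_i}\xi\,\omega^{[m-k_i]}$ in the direction of a normal section is, up
to a constant, the $L^2$ product of that section with the normal part of
$v_\xi$. Hence $|dF|\leqslant C\|\xi\|_{Z'}$ on the resolution, and
\eqref{eq:loj} follows from the usual inequality.

\begin{prop}\label{prop:sigma}
Under the hypothesis of Theorem~\ref{thm:iff}, $\cK$ is bounded below.
Normalize it by $\inf\cK=0$. There are $\eta\in(0,1)$ and $c>0$ such that,
with $\Sigma=\{\cK\leqslant\eta\}$,
\begin{enumerate}
\item[(a)] the set $\{gZ:[g]\in\Sigma\}$ is relatively compact in $\cS$;
\item[(b)] $|\nabla\cK|\geqslant c$ wherever $\cK\geqslant\eta/2$.
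\end{enumerate}
\end{prop}
\begin{proof}
Take a compact $H$-invariant neighbourhood $N$ of $H\cdot Z_0$. Choose $r>0$
smaller than the Hausdorff distance from $H\cdot Z_0$ to $\partial N$. Along
the gradient flow, $F=|\mu'|^2$ satisfies $\dot F=-2\|\mu'\|_{Z_t}^2$, and
$Z_t$ moves with speed at most $C\|\mu'\|_{Z_t}$. By \eqref{eq:loj}, as long
as it stays in $N$ a flow line with $F(0)$ small has length at most
$CF(0)^{1-\vartheta}$, and $\int F\,dt\leqslant CF(0)^{2-2\vartheta}$.

So there is a $\gamma>0$ with the following property. If $gZ\in N$ is within
$r/2$ of $H\cdot Z_0$ and $|\mu'(gZ)|\leqslant\gamma$, then its flow line
stays in $N$, has length at most $r/4$, and converges to a zero of $\mu'$.
Moreover
\begin{equation}\label{eq:loj2}
\cK(g)-\inf\cK\leqslant C|\mu'(gZ)|^{4-4\vartheta}.
\end{equation}
Such $g$ exist, so $\inf\cK>-\infty$.

Two flow lines in $Y$ remain a bounded distance apart, so their limits in
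$\cS$ lie in one $H^c$-orbit. By \eqref{eq:hess}, the zeros of $\mu'$ in an
$H^c$-orbit form one $H$-orbit. Starting closer and closer to $Z_0$, we see
that all the limits belong to $H\cdot Z_0$.

Since the Hessian is bounded, $|\nabla\cK|^2\leqslant C\cK$. Thus
$|\mu'|\leqslant\gamma$ on $\Sigma$ if $\eta$ is small. Consider the set of
$[g]\in\Sigma$ for which $gZ\in N$ is within $r/2$ of $H\cdot Z_0$. It is
closed, and it is nonempty by \eqref{eq:loj2}. It is also open, because its
points are in fact within $r/4$. As $\Sigma$ is convex, this proves (a), and
\eqref{eq:loj2} holds on all of $\Sigma$. A flow line starting in
$\{\cK\geqslant\eta/2\}$ crosses the level $\eta/2$, so (b) follows from
\eqref{eq:loj2}.
\end{proof}

\begin{lem}\label{lem:ray}
Suppose that $h\in\hp$ and that $e^{th}Z'$, $t\geqslant0$, stays in a compact
subset of $\cS$. Then it converges to some $Z_\infty$, which is fixed by the
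torus $T'$ generated by $T$ and $Jv_h$. Moreover $e^{th'}Z'\to Z_\infty$ for
every Hamiltonian $h'$ of $T'$ close to $h$.
\end{lem}
\begin{proof}
By \eqref{eq:hess} the function $\langle\mu',h\rangle$ increases to a limit
$c$ along the curve, and then \eqref{eq:loj} shows that the curve has finite
length. Its limit is fixed by $v_h$, hence by $T'$. Embed the germ
$(\cS,Z_\infty)$ equivariantly in a representation of $T'$. For large $t_0$
the point $e^{t_0h}Z'$ lies in the sum of the weight spaces on which $h$ is
negative. These weights remain negative on $h'$, and $e^{th'}$ commutes with
$e^{t_0h}$.
\end{proof}

\section{Background on the Mabuchi energy}\label{sec:back}
Let $\omega_0$ be a K\"ahler metric on a compact $m$-fold, invariant under a
Hamiltonian torus $T$, and let $\ell$ be a Hamiltonian for $T$. All
potentials will be $T$-invariant. Write $\omega_\phi=\omega_0+dd^c\phi$,
$\MA(\phi)=\omega_\phi^{[m]}$ and $\ell_\phi=\ell+v_\ell(\phi)$. The energies
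$\cE$, $\cE^\beta$ (for a closed $(1,1)$-form $\beta$) and $\cE_\ell$ vanish
at $0$ and have variations
\[ \int\dot\phi\,\MA(\phi),\qquad
\int\dot\phi\,\beta\wedge\omega_\phi^{[m-1]},\qquad
\int\dot\phi\,\ell_\phi\MA(\phi). \]
The modified Mabuchi energy $\cM$ has variation
$\int\dot\phi\,(\ell_\phi-\s(\omega_\phi))\MA(\phi)$. For any smooth volume
form $\nu$, the Chen-Tian formula reads
\begin{equation}\label{eq:CT}
\cM(\phi)=\Ent_\nu(\MA(\phi))-\cE^{\Ric\,\nu}(\phi)+\cE_\ell(\phi)
+\mathrm{const},
\end{equation}
where $\Ent_\nu(\varpi)=\int\log(\varpi/\nu)\,\varpi$. Exactly one choice of
$\ell$ makes $\cM$ invariant under $T^c$ and under adding constants. We make
that choice in (A)--(C) below.

\begin{enumerate}
\item[(A)] The weak geodesic $\phi_t$ between two smooth K\"ahler potentials
has bounded Laplacian, and is Lipschitz and convex in $t$. Along it $\cE$ is
affine and $\cM$ is convex. If $\phi_0=0$ then
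$\cM(\phi_1)-\cM(0)\geqslant\int\dot\phi_0(\ell-\s(\omega_0))\omega_0^{[m]}$.
See Berman-Berndtsson~\cite{BB}.
\item[(B)] Suppose that $T$ is maximal in the reduced automorphism group, and
that $\cM$ grows at least linearly in the $d_1$-distance modulo $T^c$ and
constants. Then the class contains an extremal metric. See \cite{CC,He}, and
the introduction of \cite{BJT} for this formulation.
\item[(C)] On $(M,\omega)$, where $\ell=\s(\omega)$, the minimizers of $\cM$
among $T$-invariant potentials of finite energy are the functions $f_g$,
$g\in H^c$, up to constants \cite{BDL,He,AJL}. The action of $H^c$ is proper
for $d_1$ \cite{DR,BJT}.
\item[(D)] We have
$d_1(\phi,\psi)\leqslant C\int|\phi-\psi|(\MA(\phi)+\MA(\psi))$. If
$\phi,\psi,\phi_1,\ldots,\phi_m$ are within $d_1$-distance $R$ of $0$, then
\[ \int|\phi-\psi|\,\omega_{\phi_1}\wedge\cdots\wedge\omega_{\phi_m}
\leqslant CR^{1-a}d_1(\phi,\psi)^a,\qquad a=2^{-m}. \]
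The constants depend only on $m$. See Darvas~\cite{Da} and \cite[\S1.2]{BJT}.
\item[(E)] A bounded $\omega_0$-psh function whose Monge-Amp\`ere measure has
bounded density is a uniform limit of smooth K\"ahler potentials along which
$\cM$ converges. To see this, smooth the density, apply Yau's theorem, and use
Ko\l odziej's stability theorem~\cite{Ko}.
\end{enumerate}

\section{The main argument}\label{sec:main}
Fix a compact $H$-invariant set $N\subset\cS$. For each $Z'\in N$ choose
smooth $T$-invariant functions $\sigma_i:M\to[0,1]$ as follows. The function
$\sigma_i$ vanishes exactly on $Z_i'$, and it equals $1$ outside a
neighbourhood of $Z'_i$, these neighbourhoods being disjoint. Near $Z_i'$ it
is a positive Hermitian form $\sum a_{pq}z_p\bar z_q$, with smooth
coefficients, in local holomorphic equations for $Z'_i$. This form induces the
same metric on the normal bundle as $\omega$. Partitions of unity give such
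functions with bounds uniform over $N$. Constants $C$ and error terms below
are uniform over $N$.

Put $\rho_i=\log\sigma_i$. On the blowup, $dd^c\rho_i=\theta_i+2\pi[E_i]$,
where $\theta_i$ is smooth, $\theta_i\geqslant-C\omega$, and $\theta_i$ is
positive on the fibres of $E_i$. So for small $\epsilon$ the form
\[ \omega'=\omega+\sum\epsilon_i\theta_i\geqslant(1-o(1))\,\omega \]
is a K\"ahler metric in $\alpha_\epsilon$. By a \emph{potential on
$Bl_{Z'}M$} we mean a $T$-invariant function $u$ on $M\setminus Z'$ such that
$u-\sum\epsilon_i\rho_i$ is a smooth K\"ahler potential for $\omega'$. The
corresponding metric is $\omega_u=\omega+dd^cu$ on $M\setminus Z'$. If $u$ is
a potential on $Bl_{gZ}M$, then $f_g+u\circ g$ is a potential on $X$. The
$T$-Hamiltonians for $\omega_u$ are the functions $\ell_u=\ell+v_\ell(u)$
with $\ell\in\tb$. From now on $\cM$ is the modified Mabuchi energy of $X$,
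and $\ell\in\tb$ is chosen to make it invariant.

\begin{prop}\label{prop:model}
For small $\epsilon$, and for $g\in H^c$ with $gZ\in N$, there are potentials
$b_g=f_g+u_{gZ}\circ g$ on $X$ and a smooth function $\cC_\epsilon$ of
$[g]\in Y$ with the following properties.
\begin{enumerate}
\item[(a)] $\nabla\cC_\epsilon=\delta(\nabla\cK+o(1))$, and
$\nabla^2\cC_\epsilon(h,h)=\sum_i\delta_i(1+o(1))\|h\|^2_{gZ_i}$.
\item[(b)] $\cM(b_g)=\cC_\epsilon(g)+o(\delta)$.
\item[(c)] $\s(\omega_{b_g})-\ell_{b_g}\geqslant-C\delta$ everywhere on $X$.
\item[(d)] The potential $u_{Z'}$ depends only on $Z'$ and $\epsilon$, and
$u_{Z'}-\sum\epsilon_i\rho_i\to0$ uniformly as $\delta\to0$.
\end{enumerate}
\end{prop}

We measure the distance from $b_g$ to a potential $u$ by
\[ \cJ_g(u)=\sup(u-b_g)-V^{-1}\big(\cE(u)-\cE(b_g)\big)\geqslant0, \]
where $V$ is the volume of $\alpha_\epsilon$.

\begin{prop}\label{prop:local}
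There is a constant $D$, depending only on $M,\omega,T$, with the following
property. Let $N_0\subset\cS$ be compact, let $N$ contain $e^hN_0$ for all
$h\in\hp$ with $|h|\leqslant D$, and let $\gamma>0$. If $\delta$ is small
enough, $gZ\in N_0$, and $u$ is a potential on $X$ with
\[ \cJ_g(u)\leqslant1,\qquad\cM(u)\leqslant\cM(b_g)+\delta, \]
then $\cJ_{g'}(u)\leqslant\gamma$ for some $g'$ with
$\mathrm{dist}([g],[g'])\leqslant D$.
\end{prop}

Now assume the hypothesis of Theorem~\ref{thm:iff}. Let $\Sigma$ be as in
Proposition~\ref{prop:sigma}, and let $\Sigma_D$ be its closed
$D$-neighbourhood in $Y$. Take $N$ large enough to contain $gZ$ for all
$[g]\in\Sigma_{D+1}$.

\begin{prop}\label{prop:exist}
Let $\epsilon$ be small, and suppose that the sublevel sets of
$\cC_\epsilon|_\Sigma$ are compact. Then $\cC_\epsilon$ has a critical point
in $\Sigma$, and $\alpha_\epsilon$ contains an extremal metric.
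\end{prop}
\begin{proof}
Let $c_\epsilon=\min_\Sigma\cC_\epsilon$. We first claim that
\begin{equation}\label{eq:gap}
\cC_\epsilon(y)\geqslant c_\epsilon+\delta\eta/4\qquad
\text{if }y\in\Sigma_D\text{ and }\cK(y)\geqslant\eta.
\end{equation}
Follow the gradient flow of $\cK$ from $y$ down to the level $\eta/2$. It
stays in $\Sigma_D$, because it preserves $\Sigma$ and does not increase
distances. By Propositions~\ref{prop:sigma}(b) and~\ref{prop:model}(a),
$\cC_\epsilon$ decreases at least $\delta/2$ times as fast as $\cK$. This
proves \eqref{eq:gap}. In particular the minimum is attained in the interior
of $\Sigma$.

Next let $v$ be the initial velocity of the geodesic from $b=b_g$ to a
potential $u$. Then $v\leqslant\sup(u-b)$ and
$\int v\,\omega_b^{[m]}=\cE(u)-\cE(b)$. Since $\s(\omega_b)-\ell_b$ has mean
zero, (A) and Proposition~\ref{prop:model}(c) give
\[ \cM(u)-\cM(b)\geqslant
\int\big(\sup(u-b)-v\big)\big(\s(\omega_b)-\ell_b\big)\omega_b^{[m]}
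\geqslant-C_1\delta\,\cJ_g(u). \]
Therefore
\begin{equation}\label{eq:tangent}
\cM(u)\geqslant\cC_\epsilon(g)-C_1\delta\,\cJ_g(u)-o(\delta),
\qquad[g]\in\Sigma_D.
\end{equation}

Put $\Lambda=c_\epsilon+\delta\eta/8$ and
$\gamma=\min\{1/4,\eta/(16C_1)\}$. Suppose that $\cM(u)<\Lambda$, and that
$\cJ_g(u)\leqslant1$ for some $[g]\in\Sigma$. As
$\cM(b_g)\geqslant c_\epsilon-o(\delta)$, Proposition~\ref{prop:local} gives
$[g']\in\Sigma_D$ with $\cJ_{g'}(u)\leqslant\gamma$. By \eqref{eq:tangent} we
have $\cC_\epsilon(g')<c_\epsilon+\delta\eta/4$, so $[g']\in\Sigma$ by
\eqref{eq:gap}. We have shown the following:
\begin{itemize}
\item[$(*)$] If $\cM(u)<\Lambda$ and $\cJ_g(u)\leqslant1$ for some
$[g]\in\Sigma$, then $\cJ_{g'}(u)\leqslant1/4$ for some $[g']$ in the compact
set $\Sigma'=\Sigma\cap\{\cC_\epsilon\leqslant c_\epsilon+\delta\}$.
\end{itemize}

Let $[g_0]$ minimize $\cC_\epsilon$ on $\Sigma$, so that
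$\cM(b_{g_0})<\Lambda$. Let $u$ be any potential with $\cM(u)<\Lambda$. By
(A) and (E), the geodesic from $b_{g_0}$ to $u$ yields a finite chain of
smooth potentials from $b_{g_0}$ to $u$, all with $\cM<\Lambda$, in which
neighbours differ by at most $1/4$ in the sup norm. Each $\cJ_g$ is
$2$-Lipschitz for this norm. Applying $(*)$ along the chain, we obtain
$\cJ_{g'}(u)\leqslant1/4$ for some $[g']\in\Sigma'$.

By Proposition~\ref{prop:model}(d), the $b_{g'}$ with $[g']\in\Sigma'$ are
uniformly bounded relative to $b_{g_0}$, modulo $T^c$ and constants. So the
set $\{\cM<\Lambda\}$ has $d_1$-distance less than some $R$ from $b_{g_0}$,
modulo $T^c$ and constants. By (E) the same holds for potentials with bounded
Laplacian, after increasing $R$.

Finally let $u$ be at distance $L>R+1$ from $b_{g_0}$ in this quotient. Join
$b_{g_0}$ by a geodesic to a translate of $u$ at distance $L'<L+1$. The point
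at distance $R+1$ along it has quotient distance at least $R$, so
$\cM\geqslant\Lambda$ there. Convexity gives
\[ \cM(u)-\cM(b_{g_0})\geqslant\frac{L}{R+1}\big(\Lambda-\cM(b_{g_0})\big). \]
Also $\cM$ is bounded below on $d_1$-balls, by \eqref{eq:CT}. Holomorphic
vector fields on $X$ descend to $M$, and those with zeros that commute with
$J\nabla\s(\omega)$ lie in $\mathfrak g^c$, by Calabi's theorem~\cite{Ca}.
Hence $T$ is maximal in the reduced automorphism group of $X$, and (B)
applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The field $J\nabla\s(\omega)$ is central in $\mathfrak g$. So we can choose a
maximal torus $T$ of the stabilizer of $Z$ in $G$ whose Lie algebra contains
both $J\nabla\s(\omega)$ and $\mu_w(Z)$. Then $\mu'(Z)=0$, and $\|h\|_Z>0$
for all nonzero $h\in\hp$. Thus $\cK$ has a nondegenerate minimum at $[1]$,
and by convexity it is proper.

A compact torus in $G^c$ that contains $T$ and preserves $Z$ lies in $H^c$.
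It preserves $\cK$, so it fixes $[1]$ and lies in $HT^c$. It therefore equals
$T$. We are now in the setting of Theorem~\ref{thm:iff} with $Z_0=Z$. The set
$\Sigma$ is compact, so Proposition~\ref{prop:exist} applies.
\end{proof}

\section{The estimates}\label{sec:est}

\subsection{The reduced energy}
For the moment let $\ell\in\tb$ be arbitrary, and let $\cM_M$ be the modified
Mabuchi energy of $M$ for this $\ell$. Consider pairs $(f,u)$ in which $f$ is
a K\"ahler potential on $M$ and $f+u$ is a potential on $X$. For
$t\in[0,1]$ the objects
\[ \omega_t=\omega+dd^c(f+tu),\qquad\ell_t=\ell+v_\ell(f+tu) \]
extend smoothly from $M\setminus Z$ to $X$. Let $\Ric_0$ and $\Delta_0$ refer
to the metric $\omega_0$ on $M$. Applying the Chen-Tian formula on $M$
formally to the singular function $u$, we define
\[ \cN(f,u)=\int\log\frac{\omega_1^m}{\omega_0^m}\,\omega_1^{[m]}
+\int_0^1\!\!\int u\big(\ell_t\,\omega_t^{[m]}
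-\Ric_0\wedge\omega_t^{[m-1]}\big)dt. \]

\begin{lem}\label{lem:B}
The functional $\cB(f,u)=\cM(f+u)-\cM_M(f)-\cN(f,u)$ has variation
\begin{multline*}
2\pi\sum_i\bigg\{(k_i-1)\int_{E_i}(\dot f+\dot u)\,\omega_1^{[m-1]}\\
+\epsilon_i\int_0^1\!\!\int_{E_i}\Big[(\dot f+t\dot u)
\big(\Ric_0\wedge\omega_t^{[m-2]}-\ell_t\,\omega_t^{[m-1]}\big)
-(\Delta_0\dot f)\,\omega_t^{[m-1]}\Big]dt\bigg\}.
\end{multline*}
\end{lem}
\begin{proof}
We suppress the sum over $i$, and note that $\dot u$ is smooth on $X$. As
currents on $X$,
\[ dd^cu=\partial_t\omega_t+2\pi\epsilon[E],\qquad
dd^c\log\frac{\omega_1^m}{\omega_0^m}=\Ric_0-\Ric(\omega_1)-2\pi(k-1)[E]. \]
The first term of $\cN$ therefore has variation
\[ \int(\dot f+\dot u)(\Ric_0-\Ric(\omega_1))\wedge\omega_1^{[m-1]}
-\int(\Delta_0\dot f)\,\omega_1^{[m]}
-2\pi(k-1)\int_E(\dot f+\dot u)\,\omega_1^{[m-1]}. \]
The variation of $\Ric_0$ is $-dd^c\Delta_0\dot f$. Moving $dd^c$ onto $u$
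and integrating in $t$, we find that
$\int_0^1\!\int u\,\Ric_0\wedge\omega_t^{[m-1]}dt$ has variation
\begin{multline*}
\int(\dot f+\dot u)\Ric_0\wedge\omega_1^{[m-1]}
-\int\dot f\,\s(\omega_0)\,\omega_0^{[m]}
-\int(\Delta_0\dot f)\,\omega_1^{[m]}\\
+2\pi\epsilon\int_0^1\!\!\int_E\Big[(\dot f+t\dot u)
\Ric_0\wedge\omega_t^{[m-2]}-(\Delta_0\dot f)\,\omega_t^{[m-1]}\Big]dt.
\end{multline*}
For $T$-invariant functions $a,b$, the expression
$\int a\,(v_\ell(b)\,\omega_t^{[m]}+\ell_t\,dd^cb\wedge\omega_t^{[m-1]})$ is
symmetric. The distribution $v_\ell(u)$ has no singular part, since $v_\ell$
is tangent to $E$. So in the same way
$\int_0^1\!\int u\,\ell_t\,\omega_t^{[m]}dt$ has variation
\[ \int(\dot f+\dot u)\,\ell_1\omega_1^{[m]}-\int\dot f\,\ell_0\omega_0^{[m]}
+2\pi\epsilon\int_0^1\!\!\int_E(\dot f+t\dot u)\,\ell_t\,\omega_t^{[m-1]}dt. \]
Combining the three formulas gives the result.
\end{proof}

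With $\rho_i$ now denoting the functions chosen for $gZ$, define
\[ \cC_\epsilon(g)=\cM_M(f_g)
+\cB\Big(f_g,\sum\epsilon_i\rho_i\circ g\Big). \]
By Lemma~\ref{lem:B} this depends on the $\rho_i$ only through the metrics
they induce on the normal bundles. So it is smooth in $g$ and left
$H$-invariant. The functional $\cN$ is natural:
$\cN(f_g,u\circ g)=\cN(0,u)$, the latter computed on $Bl_{gZ}M$.

To express the derivative of $\cC_\epsilon$, let $\mathbf F_k\to M$ be the
bundle of flags $W\subset W'\subset T_xM$ of dimensions $m-k$ and $m-k+1$. A
submanifold $Z'$ of codimension $k$ lifts to the submanifold
$\hat Z'=\{W=TZ'\}\subset\mathbf F_k$, which is a copy of the exceptional
divisor. The metric $\omega$ induces a metric on the line bundle $W'/W$. Let
$\theta$ be the curvature form of its dual. For $h\in\hb$ let $\chi_h$ be the
logarithmic derivative of the metric on $W'/W$ under $e^{th}$. Then $h$,
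$\chi_h$ and $-\Delta h$ are Hamiltonians of the same Killing field for
$\omega$, $\theta$ and $\Ric(\omega)$ respectively. Put
\[ \hat\omega_t=\omega+t\theta,\qquad\hat h_t=h+t\chi_h,\qquad
\hat\ell_t=\ell+t\chi_\ell. \]
By Lemma~\ref{lem:B}, the derivative of $\cC_\epsilon(e^{th}g)$ at $t=0$ is
the following function of $Z'=gZ$:
\begin{equation}\label{eq:mu}
\begin{aligned}
\langle\mu_\epsilon(Z'),h\rangle={}&\int_Mh\,(\ell-\s(\omega))\,\omega^{[m]}
+2\pi\sum_i(k_i-1)\int_{\hat Z'_i}\hat h_{\epsilon_i}
\hat\omega_{\epsilon_i}^{[m-1]}\\
&+2\pi\sum_i\int_0^{\epsilon_i}\!\!\int_{\hat Z_i'}
\Big[\hat h_t\,\Ric(\omega)\wedge\hat\omega_t^{[m-2]}
-(\Delta h+\hat h_t\hat\ell_t)\,\hat\omega_t^{[m-1]}\Big]dt.
\end{aligned}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:model}(a)]
For fixed $\ell$, the contribution of $Z_i'$ to \eqref{eq:mu} is a polynomial
in $\epsilon_i$. A monomial has nonzero integral over $\hat Z_i'$ only if it
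contains $\theta$ at least $k_i-1$ times, and $\theta^{k_i-1}$ has integral
$(2\pi)^{k_i-1}$ on the fibres. So the contribution is
\begin{equation}\label{eq:lead}
\delta_i\int_{Z'_i}h\,\omega^{[m-k_i]}+
\big(\text{terms of degree at least $k_i$ in $\epsilon_i$}\big).
\end{equation}
The energy $\cM$ is invariant exactly when $\mu_\epsilon(Z')$ vanishes on
$\tb$. By \eqref{eq:mu} and \eqref{eq:lead}, this linear equation for $\ell$
gives
\begin{equation}\label{eq:ell}
\ell=\s(\omega)+O(\delta).
\end{equation}
With this $\ell$ the function $\cC_\epsilon$ descends to $Y$. For $h\in\hp$
the first term of \eqref{eq:mu} vanishes, and \eqref{eq:lead} gives the
formula for $\nabla\cC_\epsilon$.

For the Hessian we differentiate along $e^{th}Z'$. The leading term of
\eqref{eq:lead} gives $\delta_i\|h\|^2_{Z_i'}$. Each higher coefficient is an
integral $\int_{\hat Z_i'}\beta$. By the Hamiltonian relations above,
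\[ d\beta=\iota_{Jv_h}\beta_1+\iota_{Jv_\ell}\beta_2, \]
where $\beta_1,\beta_2$ are $2m$-forms on $\mathbf F_{k_i}$, and $\beta_1$ is
bounded and independent of $h$. The derivative of the integral is
$\int_{\hat Z_i'}\iota_{v_h}d\beta$. The term with $\beta_2$ drops out,
because $Jv_\ell$ is tangent to $\hat Z'_i$. The term with $\beta_1$ is
quadratic in the component of $v_h$ normal to $\hat Z_i'$. That component is
determined by the $1$-jet of the component of $v_h$ normal to $Z_i'$. Hence
the higher terms contribute $O(\epsilon_i^{k_i})\|h\|_{Z_i'}^2$.
\end{proof}

\subsection{A model of positive scalar curvature}
We replace the Burns-Simanca metric by a metric with slightly positive scalar
curvature, using the momentum construction~\cite{HS}. Fix $i$ and drop the
index. On $[\epsilon,1]$ define $Q$ and $\Theta$ by
\[ Q(\epsilon)=\epsilon^k,\quad Q'(\epsilon)=(k-1)\epsilon^{k-1},\quad
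Q''(\tau)=\epsilon^{k-1}\tau^{-3/4},\qquad\Theta=\tau-\tau^{1-k}Q. \]
In terms of $x=\tau/\epsilon$ we have
\[ \Theta/\epsilon=x-x^{1-k}\big(1+(k-1)(x-1)+\epsilon^{1/4}q(x)\big), \]
where $q''=x^{-3/4}$ and $q(1)=q'(1)=0$. This vanishes at $x=1$ with slope
$1$, and it is positive for $x>1$. Since $\epsilon x\leqslant1$, it equals
$x+O(x^{2-k})$ uniformly in $\epsilon$, with the corresponding bounds on
derivatives.

Introduce $\sigma\in(0,1]$ by $d\log\sigma=d\tau/\Theta$, with $\sigma=1$ at
$\tau=1$. Define $U(\sigma)$ by $\sigma U'=\tau-\sigma$ and $U(1)=0$.
Integration gives $\log(\sigma/\tau)=O(x^{1-k})$ for $x\geqslant2$. So $\tau$
is comparable to $\epsilon+\sigma$, and
\begin{equation}\label{eq:U}
|(\sigma\partial_\sigma)^jU|\leqslant C_j\,\epsilon^{k-1}\tau^{2-k},
\qquad j\geqslant1.
\end{equation}
Up to an additive constant, $\epsilon^{-1}U(\epsilon y)-\log y$ is smooth on
each interval $[0,R]$, with uniform bounds. It follows that
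\begin{equation}\label{eq:U2}
U-\epsilon\log\sigma=O(\epsilon|\log\epsilon|),\qquad
|U|\leqslant C\epsilon|\log\sigma|.
\end{equation}
The form $dd^c(|z|^2+U(|z|^2))$ is a K\"ahler metric on the blowup of the
unit ball in $\mathbf C^k$. After scaling by $\epsilon^{-1}$, it converges
smoothly on bounded sets to the Burns-Simanca metric. Its scalar curvature is
\[ \tau^{1-k}\big(k(k-1)\tau^{k-2}-(\tau^{k-1}\Theta)''\big)
=\tau^{1-k}Q''=\epsilon^{k-1}\tau^{1/4-k}. \]
We set $u_{Z'}=\sum_iU_i(\sigma_i)$.

\begin{proof}[Proof of Proposition~\ref{prop:model}(b)--(d)]
Write $u=u_{Z'}$. Part (d) follows from \eqref{eq:U2}.

We claim that near $Z'_i$ the form $\omega_u$ is K\"ahler, and that
\begin{equation}\label{eq:scal}
\big|\s(\omega_u)-\s(\omega)-\epsilon^{k-1}\tau^{1/4-k}\big|
\leqslant C\epsilon^{k-1}\tau^{1/2-k}.
\end{equation}
Consider a point at which $\varrho=\tau^{1/2}$ is small. Choose holomorphic
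coordinates $(z,z')$ centred at a nearby point of $Z'_i=\{z=0\}$ and unitary
there, and dilate them by $\varrho^{-1}$. On bounded sets, and in every $C^j$
norm, $\varrho^{-2}\omega$ is then Euclidean up to an error $A=O(\varrho)$,
and the coefficients of $\sigma$ are $a_{pq}=\delta_{pq}+O(\varrho)$. Fix a
large $R$.

If $\sigma\leqslant R\epsilon$, then $\log(\sigma/|z|^2)$ is smooth and
$O(\varrho)$ in the charts of the blowup. So the rescaled form $\omega_u$
differs by $O(\varrho)$ from the product of the model with $\mathbf C^{m-k}$.
The scalar curvatures differ by $O(\varrho^{-1})$ before rescaling. This is
\eqref{eq:scal}, since $\tau$ is comparable to $\epsilon$.

If $\sigma\geqslant R\epsilon$, put $\kappa=(\epsilon/\tau)^{k-1}$. By
\eqref{eq:U}, the rescaled model is $\omega_{Euc}+\kappa B$ with $B$ bounded,
and the rescaled $\omega_u$ is $\omega_{Euc}+A+\kappa(B+O(\varrho))$. Scalar
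curvature is a smooth function of the $2$-jet of the metric. So the mean
value theorem gives
\[ \s\big(\omega_{Euc}+A+\kappa(B+O(\varrho))\big)-\s(\omega_{Euc}+A)
=\s(\omega_{Euc}+\kappa B)+O(\kappa\varrho). \]
Multiplying by $\varrho^{-2}$ gives \eqref{eq:scal} again.

Since $v_\ell$ is tangent to $Z'_i$, we have $v_\ell(\sigma)=O(\sigma)$, and
so $v_\ell(u)=O(\epsilon^{k-1}\tau^{2-k})$. For $\tau$ below a fixed
$\tau_0$, the positive term $\epsilon^{k-1}\tau^{1/4-k}$ dominates both this
and the error in \eqref{eq:scal}. Elsewhere $u=O(\delta)$ in $C^4$. Together
with \eqref{eq:ell} this proves (c).

For (b), Lemma~\ref{lem:B} and \eqref{eq:U2} show that replacing
$\sum\epsilon_i\rho_i$ by $u$ changes $\cB$ by
$O(\sum\epsilon_i^{k_i}|\log\epsilon_i|)=o(\delta)$. It remains to show that
$\cN(0,u)=o(\delta)$. The local descriptions above give
$\omega\leqslant C\omega_u$ and
\begin{equation}\label{eq:vol}
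|\omega_u^j\wedge\omega^{m-j}-\omega^m|\leqslant
C(\epsilon/\sigma)^{k-1}\omega^m.
\end{equation}
Near $Z'_i$ the distribution of $\sigma$ under $\omega^m$ is comparable to
$\sigma^{k-1}d\sigma$. Let $F=\omega_u^m/\omega^m$. The integral of $F-1$ is
cohomological, and is $O(\sum\epsilon_i^{k_i})$. The contribution of
$Z'_i$ to the integral of $F\log F-F+1$ is at most a constant times
\[ \int_0^\epsilon\epsilon^{k-1}\Big(1+\log\frac\epsilon\sigma\Big)d\sigma
+\int_\epsilon^1\epsilon^{2k-2}\sigma^{1-k}d\sigma
=O(\epsilon^k|\log\epsilon|). \]
So the entropy term of $\cN$ is $o(\delta)$. By \eqref{eq:U} we have
$\|u\|_{L^1}=O(\delta)$ and $v_\ell(u)=O(\max\epsilon_i)$. By \eqref{eq:U2}
and \eqref{eq:vol}, the remaining term of $\cN$ therefore equals
$\int u(\ell-\s(\omega))\omega^{[m]}+o(\delta)$. This is $o(\delta)$ by
\eqref{eq:ell}.
\end{proof}

\subsection{Metrics of low energy}
The next argument adapts the semicontinuity argument of \cite{BJT}, including
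its choice of reference measure, to a moving centre.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
By the properness in (C), we can choose $D$ so that
$\mathrm{dist}([g],[1])\leqslant D$ whenever $\sup f_g=0$ and
$\cE(f_g)\geqslant-V_M$. Here $V_M$ is the volume of $M$.

Suppose that the conclusion fails along a sequence with $\delta\to0$.
Transporting by $g$, we obtain centres $Z^j$ and potentials
$u_j=\phi_j+\sum\epsilon_i\rho_i$ on $X_j=Bl_{Z^j}M$. We normalize them by
$\sup\phi_j=0$. After passing to a subsequence, $Z^j$ and the functions
$\sigma_i$ converge smoothly, and so do the manifolds $X_j$. We take
$\omega'$ as the reference metric on $X_j$. By
Proposition~\ref{prop:model}(d), $\cE(\phi_j)\geqslant-V_M-o(1)$.

\emph{Step 1: the entropy is bounded.}
Let $r_j=\sum(k_i-1)\rho_i$, with limit $r$. The measure
$\nu_j=e^{-r_j}\omega^{[m]}$ is a smooth positive volume form on $X_j$, and
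\[ \Ric\,\nu_j=\Ric(\omega)+\sum(k_i-1)\theta_i\geqslant-C\omega. \]
Let $\cM_j$ be given by \eqref{eq:CT} with $\nu=\nu_j$ and constant zero. At
the model potential $u_{Z^j}$ it tends to $\int r\,\omega^{[m]}$, by
Proposition~\ref{prop:model}(d) and \eqref{eq:vol}. Hence
\begin{equation}\label{eq:upper}
\limsup\cM_j(\phi_j)\leqslant\int r\,\omega^{[m]}.
\end{equation}
Since $\phi_j\leqslant0$ has bounded energy and
$\Ric\,\nu_j\geqslant-C\omega'$, the energy terms in $\cM_j(\phi_j)$ are
bounded below. So $\Ent_{\nu_j}(\MA(\phi_j))\leqslant C$. Write $\Ent$ for
entropy relative to $\omega^{[m]}$. Jensen's inequality gives, for any
function $a$,
\begin{equation}\label{eq:jensen}
\int a\,\MA(\phi_j)\leqslant\Ent(\MA(\phi_j))
+V\log\Big(V^{-1}\!\int e^a\omega^{[m]}\Big).
\end{equation}
For $p>1$ close to $1$, the integrals of $e^{-pr_j}$ are bounded. Taking
$a=-pr_j$, we conclude that $\Ent(\MA(\phi_j))\leqslant C$.

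\emph{Step 2: strong convergence.}
The $\phi_j$ are uniformly quasi-psh in the charts of $X_j$. So along a
subsequence both $\phi_j$ and $u_j$ converge, in every $L^p$, to a
$T$-invariant $\omega$-psh function $u$ on $M$ with $\sup u=0$. Let
$\psi\geqslant u$ be a smooth $T$-invariant K\"ahler potential on $M$. For
suitable $t_j\to0$, the function $\psi_j=(1-t_j)\psi$ is a K\"ahler potential
for $\omega'$, and $\MA(\psi_j)=\omega_\psi^{[m]}+o(1)\nu_j$. Hartogs' lemma
in the charts of $X_j$ gives
\begin{equation}\label{eq:hartogs}
\phi_j\leqslant\psi_j+o(1).
\end{equation}
Hence $\cE(\psi)\geqslant-V_M$. Letting $\psi$ decrease to $u$, we get
$\cE(u)\geqslant-V_M$.

In particular $u$ has zero Lelong numbers. By Demailly-Koll\'ar~\cite{DK},
for each $A>0$ the functions $e^{-Au_j}$ are bounded in $L^1$ for large $j$.
As $u_j\leqslant\phi_j\leqslant0$, it follows that $e^{A|\phi_j-u|}\to1$ in
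$L^1$. Applying \eqref{eq:jensen} and letting $A\to\infty$ gives
$\int|\phi_j-u|\MA(\phi_j)\to0$.

Write $o_\psi(1)$ for a quantity whose absolute value has $\limsup_j$ tending
to $0$ as $\psi$ decreases to $u$. The same use of \eqref{eq:jensen} gives
$\int(\psi-u)\MA(\phi_j)=o_\psi(1)$. Also
$\int(\psi-u)\,\omega_\psi^m\to0$, because $\psi\to u$ in $d_1$. By (D) we
obtain
\begin{equation}\label{eq:d1}
d_1(\phi_j,\psi_j)=o_\psi(1).
\end{equation}
Integrating by parts against a test function on $M$ and using (D), we deduce
that $\MA(\phi_j)\to\omega_u^{[m]}$ weakly on $M$.

\emph{Step 3: the limit is a minimizer.}
By \eqref{eq:d1}, (D) and \eqref{eq:ell} we have
$\cE_\ell(\phi_j)=\cE_{\s(\omega)}(\psi)+o_\psi(1)$. The difference
$\cE^{\Ric\,\nu_j}(\psi_j)-\cE^{\Ric\,\nu_j}(\phi_j)$ is the integral of
$\psi_j-\phi_j$ against $\Ric\,\nu_j$ wedged with a positive form. Write
$\Ric\,\nu_j=(\Ric\,\nu_j+C\omega')-C\omega'$. Using \eqref{eq:hartogs} for
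the first summand and (D) for the second, we get
\[ -\cE^{\Ric\,\nu_j}(\phi_j)\geqslant-\cE^{\Ric\,\nu_j}(\psi_j)-o_\psi(1). \]
For fixed $\psi$, the Poincar\'e-Lelong formula gives
\[ \cE^{\Ric\,\nu_j}(\psi_j)\to\cE^{\Ric(\omega)}(\psi)
+\int r\,(\omega_\psi^{[m]}-\omega^{[m]}). \]
There is no term on the exceptional divisors, since $(m-1,m-1)$-forms pulled
back from $M$ vanish on them. Relative entropy is lower semicontinuous in
both arguments, so
\[ \liminf\Ent_{\nu_j}(\MA(\phi_j))\geqslant
\Ent(\omega_u^{[m]})+\int r\,\omega_u^{[m]}. \]
Insert these estimates in \eqref{eq:upper} and let $\psi$ decrease to $u$.
Since $r$ is upper semicontinuous,
$\limsup\int r\,\omega_\psi^m\leqslant\int r\,\omega_u^m$. The result is
\[ \Ent(\omega_u^{[m]})-\cE^{\Ric(\omega)}(u)+\cE_{\s(\omega)}(u)\leqslant0. \]
Thus $u$ minimizes the modified Mabuchi energy of $M$. By (C), $u=f_{g_1}$
for some $g_1\in H^c$, and $\mathrm{dist}([g_1],[1])\leqslant D$. We may take
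$g_1=e^h$ with $h\in\hb$, so that $g_1Z^j\in N$.

In particular $u$ is smooth, and we may take $\psi=u$ in Step 2. Then
$d_1(\phi_j,\psi_j)\to0$ and $\sup(\phi_j-u)\leqslant o(1)$. By
Proposition~\ref{prop:model}(d), the model potential
$f_{g_1}+u_{g_1Z^j}\circ g_1$ equals $u+\sum\epsilon_i\rho_i+o(1)$ uniformly.
So $\cJ_{g'}\to0$ along our sequence for $g'=g_1g$, which is a contradiction.
\end{proof}

\section{K-stability and colliding points}\label{sec:stab}
Suppose that $v_h$ is tangent to $Z'$. Its flow leaves $\cN$ unchanged, so
$\langle\mu_\epsilon(Z'),h\rangle$ is the derivative of the modified Mabuchi
energy of $Bl_{Z'}M$ along this flow. This is the relative Futaki invariant
in Theorem~\ref{thm:iff}, where $\lambda(e^{-t})=e^{th}$.

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
The implication (i)$\Rightarrow$(ii) is \cite[Corollary 1]{AJL}.

Let $\lambda$ be as in (iii). Blowing up the family $\lambda(t)Z'$ in
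$M\times\mathbf C$ gives a smooth $T$-equivariant test-configuration with
central fibre $Bl_{Z_\lambda}M$. It is not a product, since a torus larger
than $T$ acts on the central fibre. As the central fibre is smooth, the
relative Donaldson-Futaki invariant is a positive multiple of the relative
Futaki invariant of $\lambda$ (see \cite{La}). So (ii) implies (iii).

Assume (iii). By Proposition~\ref{prop:exist} it is enough to show that the
sublevel sets of $\cC_\epsilon|_\Sigma$ are compact. Suppose not, so that
$\cC_\epsilon$ is bounded above on a divergent sequence in $\Sigma$. The set
$\Sigma$ is convex, and $\cC_\epsilon$ is convex on it by
Proposition~\ref{prop:model}(a). So the segments from a fixed point to this
sequence subconverge to a ray $[e^{th}g]$ in $\Sigma$, with $0\ne h\in\hp$,
on which $\cC_\epsilon$ is bounded above.

Let $Z_\infty\in N$ and $T'$ be given by Lemma~\ref{lem:ray} for $Z'=gZ$. The
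limiting slope of $\cC_\epsilon$ along the ray is
$\langle\mu_\epsilon(Z_\infty),h\rangle\leqslant0$. On the Lie algebra of
$T'$, the linear function $\mu_\epsilon(Z_\infty)$ is therefore either zero,
or negative on an open set whose closure contains $h$. In both cases there is
a rational $h'\notin\tb$, arbitrarily close to $h$, with
$\langle\mu_\epsilon(Z_\infty),h'\rangle\leqslant0$. A multiple of $h'$
generates a subgroup $\lambda$ with $Z_\lambda=Z_\infty$, contradicting (iii).
\end{proof}

For the rest of the paper $\omega$ is cscK, $Z$ consists of distinct points
$p_i$, and all the $\epsilon_i$ equal $\epsilon$. Take $\ell$ to be the
constant $\hat s$, so that $\cM$ is the usual Mabuchi energy.
Lemma~\ref{lem:B} and \eqref{eq:mu} also hold with the trivial torus in place
of $T$. The function $\chi_h$ has average $\Delta h/m$ on each exceptional
divisor. So for $h$ of mean zero, \eqref{eq:mu} becomes
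\begin{equation}\label{eq:pts}
\langle\mu_\epsilon(q),h\rangle=(2\pi)^m\sum_i
\big(A_\epsilon h(q_i)+B_\epsilon\Delta h(q_i)\big),
\end{equation}
where
\[ A_\epsilon=\frac{\epsilon^{m-1}}{(m-2)!}-\frac{\hat s\epsilon^m}{m!},\qquad
B_\epsilon=\frac{(m-2)\epsilon^m}{m!}-\frac{\hat s\epsilon^{m+1}}{(m+1)!}. \]
Compare \cite[Section 6]{Sz12}. Put $\kappa_\epsilon=B_\epsilon/A_\epsilon$.
Then \eqref{eq:pts} is a positive multiple of the moment map on $M^n$ for the
K\"ahler form $\omega-\kappa_\epsilon\Ric(\omega)$. Thus $\cC_\epsilon$
extends to all of $G^c$ as the corresponding Kempf-Ness functional. The next
result says that nearby points attract each other.

\begin{prop}\label{prop:collide}
Let $n\geqslant2$, and let $d(g)$ be the least distance between two of the
points $gp_i$. There is a constant $c_m>0$ such that for small $\epsilon$
\[ \inf\cM\leqslant\cC_\epsilon(g)+c_m\epsilon^m\log d(g)+C_\epsilon
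\qquad\text{for all }g\in G^c. \]
\end{prop}
\begin{proof}
Constants in this proof may depend on $\epsilon$, but not on $g$. Put $q=gp$.
Choose $\rho_i=\log\sigma_i\leqslant0$ for each point $q_i$ separately, with
uniform bounds, and without asking for disjoint supports. For small
$\epsilon$ the function $\sum\epsilon\rho_i$ is still a potential on $Bl_qM$.
On $E_i$ we have $\omega_t=t\omega_1$, and forms pulled back from $M$ vanish.
So Lemma~\ref{lem:B} shows that for every potential $u$ on $Bl_qM$,
\begin{equation}\label{eq:split}
\cM(f_g+u\circ g)=\cC_\epsilon(g)+\cN(0,u)
+2\pi\Big(m-1-\frac{\epsilon\hat s}{m+1}\Big)
\sum_i\cE_i(u-\epsilon\rho_i)+\mathrm{const},
\end{equation}
where $\cE_i$ is the Monge-Amp\`ere energy of $(E_i,\epsilon\theta_i)$.

Let $u_0$ be the largest $\omega$-psh function below $\min_i\epsilon\rho_i$.
It is at least $\sum\epsilon\rho_i$. By \cite[Lemma 3.7]{DDL}, its
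Monge-Amp\`ere measure on $M\setminus q$ is at most
$\sum(\omega+\epsilon\theta_i)^m$, which is a smooth volume form on $Bl_qM$.
Smoothing as in (E), we obtain a potential $u$ with
\[ \sum\epsilon\rho_i-1\leqslant u\leqslant\min_i\epsilon\rho_i+1,\qquad
\omega_u^m\leqslant2\sum(\omega+\epsilon\theta_i)^m. \]
The density $\omega_u^m/\omega^m$ is bounded in $L^p$ for some $p>1$. So the
entropy and $\int|u|\,\omega_u^m$ are bounded. For $j<m$, Lelong's
monotonicity formula shows that $\omega_u^j\wedge\omega^{m-j}$ gives mass at
most $Cr^2$ to balls of radius $r$. So $\int|u|\,\omega_u^j\wedge\omega^{m-j}$
is bounded too, and $\cN(0,u)\leqslant C$. Also
$\cE_i(u-\epsilon\rho_i)\leqslant C$ for each $i$. This suffices when $d(g)$
is bounded below.

Otherwise suppose that $q_1,q_2$ are the closest pair. Take coordinates
$(z_1,z')$, unitary at $q_1=0$, in which $q_2=(d,0)$ with $d$ comparable to
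$d(g)$. Let $\Phi$ be a bounded local potential for $\omega$. The map
$\Psi(z)=(z_1(z_1-d),z')$ is a two-sheeted branched cover of a fixed ball,
unbranched over the origin, and $\Psi^{-1}(0)=\{q_1,q_2\}$. The maximum of
$u+\Phi$ over the fibres of $\Psi$ is plurisubharmonic and bounded above by
$C$. It has a logarithmic pole of weight $\epsilon$ at the origin. By the
Schwarz lemma, $u\leqslant\epsilon\log|\Psi|^2+C$. Hence on $E_1$
\[ u-\epsilon\rho_1\leqslant
\epsilon\log\frac{d^2|z_1|^2+|z'|^2}{|z|^2}+C. \]
The first term on the right has energy $(2\pi)^{m-1}\epsilon^m(\log d^2)/m!$.
Since $\cE_1$ is monotone, the result follows from \eqref{eq:split}.
\end{proof}

We use the following facts about the moment map $\sum\mu(q_i)$ on the compact
K\"ahler manifold $M^n$ (see \cite{GRS,Sj}). If $\overline{G^c\cdot p}$
contains zeros, then they form one $G$-orbit, and the gradient flow of the
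norm squared of the moment map converges to that orbit. In this case there
are $p'\in G^c\cdot p$ and $h$ such that $q=\lim_{t\to\infty}e^{th}p'$ lies
in the $G^c$-orbit of a zero, and $\sum h(q_i)=0$. If there are no zeros,
then there is such a limit $q$ with $\sum h(q_i)<0$. The statements about
zeros and the flow also hold for $\sum(\mu+\kappa_\epsilon\Delta\mu)(q_i)$.
By equivariance, a flow line starting at a $T$-fixed point stays in its
$H^c$-orbit.

\begin{proof}[Proof of Theorem~\ref{thm:points}]
We show in both cases that existence is equivalent to (a) and (b), with
$\kappa_\epsilon=B_\epsilon/A_\epsilon$. When $\omega$ is K\"ahler-Einstein,
$\Delta\mu$ is a multiple of $\mu$. Then (b) is polystability and implies
(a), so this will prove (1) as well.

Suppose that (a) fails, and take $q=\lim e^{th}p'$ as above. The limiting
slope of $\cC_\epsilon$ along this ray is given by \eqref{eq:pts}. If
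$\sum h(q_i)<0$, the slope is negative for small $\epsilon$. Otherwise
$\sum h(q_i)=0$ and two of the $q_i$ coincide. The slope is then $0$ in the
K\"ahler-Einstein case, and $O(\epsilon^3)$ when $m=2$. The flow of $v_h$
converges exponentially, so along the ray $\log d\leqslant C-ct$, with $c>0$
independent of $\epsilon$. In each case Proposition~\ref{prop:collide} shows
that $\cM$ is unbounded below for small $\epsilon$. (When $n=1$ only the
first case occurs, and we use \eqref{eq:split} with $u=\epsilon\rho_1$.) By
(A) there is no cscK metric.

Now suppose that (a) holds, and move $p$ so that $T\subset G$ is a maximal
compact torus in its stabilizer in $G^c$. The gradient flow shows that the
hypothesis of Theorem~\ref{thm:iff} is satisfied.

If $\alpha_\epsilon$ contains a cscK metric, then $\ell=\hat s$. By the proof
of Theorem~\ref{thm:iff}, the sublevel sets of $\cC_\epsilon|_\Sigma$ are
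compact, so $\cC_\epsilon$ has a critical point. At the corresponding
$q\in H^c\cdot p$, the moment map \eqref{eq:pts} vanishes on the Lie algebra
of $H$. It also lies in that Lie algebra, because $q$ is fixed by $T$. So it
is zero, which is (b).

Conversely, if (b) holds then the gradient flow gives a zero of
\eqref{eq:pts} in $H^c\cdot p$. Hence the invariant choice of $\ell$ is
$\hat s$, and the convex function $\cC_\epsilon$ has a critical point in $Y$.
This critical point is nondegenerate because $T$ is maximal, so
$\cC_\epsilon$ is proper. Proposition~\ref{prop:exist} gives an extremal
metric, which is cscK since $\ell$ is constant.
\end{proof}

Finally we show that the hypothesis of Theorem~\ref{thm:iff} cannot be
omitted. Take six distinct points in $\mathbf P^2$ with equal weights, exactly
four of them on a given line. This configuration is semistable but not
polystable, and its stabilizer is trivial. So the blowup has no holomorphic
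vector fields, and by Theorem~\ref{thm:points} it has no extremal metric in
$\alpha_\epsilon$ for small $\epsilon$.

On the other hand, suppose that a nontrivial $\lambda$ has a limit $q$
consisting of six distinct points. By \eqref{eq:pts} its Futaki invariant is a
positive multiple of $\sum h(q_i)$, and this sum is nonnegative by
semistability. If it were zero, then $q$ would be semistable. But among six
distinct fixed points of $\lambda$ at least five are collinear, so $q$ is
unstable. Hence condition (iii) holds, while (i) fails.

\end{document}
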